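\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\calz}{\mathcal{Z}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cofib}{\operatorname{cofib}}
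\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Mot}{\operatorname{Mot}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Knum}{K_0^{\mathrm{num}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{problem}[thm]{Problem}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Twists, phantoms, and orbifold presentations of noncommutative spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
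The gluing of functors that underlies categorical Picard--Lefschetz theory is used to prove structure theorems for arbitrary smooth and proper dg categories over $\CC$. We show (i) that the twist of a functor can be killed by gluing on two copies of any category through which it factors, (ii) that two categories become equivalent after gluing on phantoms if and only if their noncommutative motives are isometric for the Euler form, and (iii) that every smooth and proper category is a semiorthogonal component of a $\ZZ/6$-orbifold of a category with a full exceptional collection. The last statement answers Orlov's question on geometric realizations affirmatively up to one finite group quotient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Katzarkov, Pandit and Spaide \cite{KPS} propose to study a noncommutative space as one studies the total space of a Lefschetz fibration: by gluing it from simple pieces and keeping track of the monodromy. This paper asks how much of noncommutative geometry such a method can reach, and what invariants remain once simple pieces may be added freely. We answer both questions for all smooth and proper categories. The next three subsections explain the questions, and \S\ref{subsec:results} states the answers.

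\subsection{Categorical Picard--Lefschetz theory: twists and Seifert forms.}

Let $R:\calb\to\cala$ be a functor with right adjoint $R^!$. Its \emph{twist} is the endofunctor
\[
D_R=\fib(RR^!\to\id_{\cala}).
\]
When $R$ is the restriction from a Fukaya--Seidel category to the Fukaya category of the fiber, a shift of $D_R$ is the monodromy. Two spherical functors with the same target can be glued to a single one, and the shifted twists then multiply \cite[\S3.2]{KPS}. Geometrically, one has merged two groups of critical values.

The first invariant of a Lefschetz fibration is its Seifert form, which is up to sign the Euler form of the category of thimbles \cite{Se}. In high-dimensional topology this invariant is complete: simple fibered links are classified by their Seifert forms \cite{Du,Ka}. For a general smooth and proper category $\cala$, the role of the lattice of thimbles is played by the noncommutative motive $U(\cala)$ in the sense of Kontsevich and Tabuada \cite{Ta}. Morphisms of motives are $K_0$-classes of functors, and the class of the bimodule $\Hom_{\cala}(-,-)$ is an Euler form on $U(\cala)$. A fully faithful functor preserves this form.

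\begin{question}\label{q:realize}
Which isometric embeddings of motives come from fully faithful functors? To what extent does the motive, with its Euler form, determine the category?
\end{question}

\subsection{What the motive forgets: phantoms and stabilization.}

Two things stand in the way of a naive answer. First, categories have moduli that their motives do not see. All noncommutative projective planes, for instance, have the same motive and the same Euler form. Second, there are nonzero categories whose motive is zero. These \emph{phantoms} were discovered in \cite{GO,BBKS}, and they occur even on rational surfaces \cite{Kr} and on dg quivers with three vertices \cite{LS}. See \cite{So,Ma} for their relation to Chow motives and to cohomological invariants.

The strongest result we know of in the direction of Question \ref{q:realize} is due to Efimov \cite{Ef}. Using a version of Wall's finiteness obstruction, he proved that a smooth and proper category embeds in a category with a full exceptional collection as soon as the class of its diagonal is a sum of exterior products. In particular every phantom embeds in this way. His theorem concerns categories whose motive is a sum of copies of the unit, and so it leaves out, for example, every curve of positive genus.

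\begin{question}\label{q:stable}
Allow a category to be enlarged by gluing on phantoms, or exceptional objects, or pieces from some other fixed list. What is a complete invariant for the resulting notion of stable equivalence?
\end{question}

\subsection{From thimbles to arbitrary spaces: orbifolds.}

A category of thimbles has a full exceptional collection, so its Hochschild homology lies in degree zero. A Calabi--Yau category of positive dimension is therefore never a component of such a category. Mirror symmetry gets around this with finite groups. If $X$ is a Fermat hypersurface and $H$ is its group of diagonal symmetries, then $\Perf([X/H])$ has a full exceptional collection, and $\Perf(X)$ is the equivariant category for the action of the character group of $H$. One would expect this to be a special feature of very symmetric varieties.

\begin{question}\label{q:orbifold}
Which categories are components of an \emph{orbifold} $\cale^G$, where $G$ is a finite group acting on a category $\cale$ with a full exceptional collection?
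\end{question}

Orlov showed that such a category $\cale$ is \emph{geometric}, that is, admissible in the derived category of a smooth projective variety. He asked whether every smooth and proper category is geometric \cite[Question 4.4]{Or}; see also the survey \cite{Pe}. Question \ref{q:orbifold} thus bears on how far a general noncommutative space can be from a commutative one.

\subsection{Main results}\label{subsec:results}

From now on all categories are smooth and proper. Our basic tool is a surgery that removes the twist of a functor.

\begin{thm}\label{thm:surgery}
Let $R:\calb\to\cala$ be a functor whose twist $D_R$ factors through a category $\calf$. Then $R$ extends to a functor
\[
R^+:\calb^+=\langle\calf,\calb,\calf\rangle\longrightarrow\cala
\]
whose twist is zero. Equivalently, the right adjoint of $R^+$ is fully faithful.
\end{thm}

Only one copy of $\calb$ occurs in $\calb^+$. This is what makes it possible to answer Questions \ref{q:realize} and \ref{q:stable}.

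\begin{thm}\label{thm:classification}
Let $\cala$ and $\calb$ be categories over $\CC$.
\begin{enumerate}
\item A morphism $U(\cala)\to U(\calb)$ preserves Euler forms if and only if it is induced by a fully faithful functor $\cala\to\langle\calb,\calp\rangle$ for some gluing of $\calb$ with a phantom $\calp$.
\item The motives of $\cala$ and $\calb$ are isometric if and only if there is a category with two semiorthogonal decompositions
\[
\langle\cala,\calp'\rangle=\langle\calb,\calp\rangle
\]
in which $\calp$ and $\calp'$ are phantoms.
\end{enumerate}
\end{thm}

Thus the two obstacles above are the same: all moduli that are invisible to the motive and its Euler form can be absorbed by phantoms. Theorem \ref{thm:general} proves the corresponding statement over any field and for any list of allowed pieces. Efimov's embedding theorem is the case where the pieces are exceptional objects and $\calb=0$.

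Next we show that the orbifold of a phantom can be far from a phantom.

\begin{thm}\label{thm:seed}
There is a phantom $\calp$ over $\CC$ with an action of $G=\ZZ/6$ such that $\calp^G$ contains an exceptional object. No group of smaller order has this property.
\end{thm}

This leads to the answer to Question \ref{q:orbifold}: every category occurs.

\begin{thm}\label{thm:orbifold}
Let $\calc$ be a smooth and proper category over $\CC$.
\begin{enumerate}
\item There is a category $\cale$ with a full exceptional collection and an action of $G=\ZZ/6$ such that $\calc$ is an admissible subcategory of $\cale^G$.
\item The same holds for $G=(\ZZ/6)^2$, and one can then arrange in addition that
\[
U(\cale^G)\simeq U(\calc)^{\oplus m}\oplus\one^{\oplus r}
\]
for some $r\geq0$ and some $m\geq1$ that is independent of $\calc$.
\end{enumerate}
\end{thm}

As far as we know, this is new already when $\calc$ is the derived category of a general smooth projective variety. Part (2) says that, up to multiplicities and copies of the unit, every motive arises as the motive of a Fermat hypersurface does. For general $\calc$, part (1) shows that Orlov's question has a positive answer if one finite group quotient is allowed. We do not decide the question as originally posed.

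Several ingredients have precedents. The use of Thomason's theorem on dense subcategories, in Lemma \ref{lem:factor}, follows Efimov \cite{Ef}. The phantom in Theorem \ref{thm:seed} starts from the coprime torsion construction of Gorchinskiy and Orlov \cite{GO}. That groups of order $pq$ escape the constraints of Smith theory is a classical observation of Conner and Floyd \cite{CF}. In operator algebras, Barlak and Szab\'o \cite{BS} use a similar mechanism to reduce the universal coefficient problem to finite group actions on the Cuntz algebra $\calo_2$.

\subsection{Organization of the paper}

Section \ref{sec:surgery} proves Theorem \ref{thm:surgery}, using nothing beyond the calculus of adjoint functors. Section \ref{sec:motives} introduces motives and deduces Theorem \ref{thm:classification}. Section \ref{sec:phantom} constructs the phantom of Theorem \ref{thm:seed} from two surfaces of general type. Section \ref{sec:orbifold} proves Theorem \ref{thm:orbifold}. Section \ref{sec:further} lists some problems that remain open.

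\subsection{Notation and conventions}

\begin{itemize}
\item[-] $k$ is a field. In Sections \ref{sec:phantom}--\ref{sec:further}, $k=\CC$.

\item[-] A \emph{category} is a smooth and proper, idempotent complete, $k$-linear stable $\infty$-category. Equivalently, it is a smooth and proper dg category up to Morita equivalence. Functors are exact and $k$-linear, and $\Hom$ denotes the mapping complex.

\item[-] We have $\Fun(\cala,\calb)\simeq\cala^{\mathrm{op}}\otimes\calb$, and this category is split-generated by the functors $\Hom(a,-)\otimes b$ (see \cite{TV}). Every functor $F$ has a left adjoint $F^*$ and a right adjoint $F^!$. In particular, the image of a fully faithful functor is admissible.

\item[-] In a semiorthogonal decomposition $\langle\cala_1,\dots,\cala_n\rangle$ there are no morphisms from $\cala_j$ to $\cala_i$ for $j>i$. The components are smooth and proper. By mutation they can be put in any order, up to equivalence. Both orthogonals of an admissible subcategory are equivalent to the quotient by it, which we call its \emph{complement}.

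\item[-] Actions of a finite group $G$ are $k$-linear and homotopy coherent, and $\cala^G$ is the category of homotopy fixed points. In characteristic zero it is smooth and proper, and it agrees with the category of coinvariants. Hence $(\cala\otimes\cala')^{G\times G'}\simeq\cala^G\otimes\cala'^{G'}$. A decomposition $\cala=\langle\cala_1,\dots,\cala_n\rangle$ with $G$-stable components gives $\cala^G=\langle\cala_1^G,\dots,\cala_n^G\rangle$. See \cite{El1} and \cite[\S3]{BP}.
\end{itemize}

\section{Gluing functors and killing twists}\label{sec:surgery}

This section proves Theorem \ref{thm:surgery}. We first recall the gluing construction of \cite[\S3.2]{KPS}, which makes sense without any sphericity assumption. We then apply it twice. The first gluing gives $R$ a section, and the second makes its right adjoint fully faithful.

\begin{construction}\label{con:glue}
Given functors $P:\calu\to\calw$ and $Q:\calv\to\calw$, let $(P\downarrow Q)$ be the category of triples $(u,v,\phi:Pu\to Qv)$. Its mapping complexes are
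\begin{equation}\label{eq:hom}
\Hom\big((u,v,\phi),(u',v',\phi')\big)=\Hom(u,u')\times_{\Hom(Pu,Qv')}\Hom(v,v').
\end{equation}
We embed $\calu$ by $u\mapsto(u[-1],0,0)$ and $\calv$ by $v\mapsto(0,v,0)$. Then
\[
(P\downarrow Q)=\langle\calu,\calv\rangle,\qquad \Hom(u,v)=\Hom_{\calw}(Pu,Qv).
\]
This category is smooth and proper. Conversely, any category with a decomposition $\langle\calu,\calv\rangle$ is equivalent both to $(\gamma\downarrow\id_{\calv})$ and to $(\id_{\calu}\downarrow\gamma^!)$, where $\gamma:\calu\to\calv$ is its gluing functor. See \cite[\S4]{KL} and \cite[\S3]{Or}.

If $P$ and $Q$ are $G$-equivariant, then $G$ acts on $(P\downarrow Q)$. Since limits commute with limits, $(P\downarrow Q)^G=(P^G\downarrow Q^G)$.
\end{construction}

\begin{defn}
Let $R:\calb\to\cala$ be a functor. A \emph{section} of $R$ is a functor $I:\cala\to\calb$ together with an equivalence $RI\to\id_{\cala}$. The \emph{defect} of the section is the cofiber of the adjoint transformation $I\to R^!$.
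\end{defn}

\begin{lem}\label{lem:section}
Let $R:\calb\to\cala$ be a functor, and suppose that $D_R\simeq NJ$ with $J:\cala\to\calf$ and $N:\calf\to\cala$. Then $R$ extends to a functor $R_1:\calb_1=\langle\calf,\calb\rangle\to\cala$ that has a section whose defect factors through $\calf$.
\end{lem}

\begin{proof}
Put $\calb_1=(N\downarrow R)$ and $R_1(x,b,\phi)=\cofib(\phi:Nx\to Rb)$. This extends $R$. For $a\in\cala$ we have
\begin{align*}
\Hom(R_1(x,b,\phi),a)&=\fib\big(\Hom(b,R^!a)\to\Hom(Nx,RR^!a)\to\Hom(Nx,a)\big)\\
&=\Hom(Nx,D_Ra)\times_{\Hom(Nx,RR^!a)}\Hom(b,R^!a).
\end{align*}
Comparison with \eqref{eq:hom} gives
\[
R_1^!=\big(N^!D_R,\;R^!,\;NN^!D_R\to D_R\to RR^!\big).
\]
The counit of this adjunction is the evident map
\[
\cofib(NN^!D_R\to RR^!)\to\cofib(D_R\to RR^!)=\id_{\cala}.
\]

Now define
\[
I=\big(J,\;R^!,\;NJ\simeq D_R\to RR^!\big).
\]
The unit $J\to N^!NJ\simeq N^!D_R$ and the identity of $R^!$ define a transformation $\sigma:I\to R_1^!$. By the triangle identity for $N\dashv N^!$, the composite of $R_1\sigma$ with the counit is the canonical equivalence $R_1I\simeq\cofib(D_R\to RR^!)=\id_{\cala}$. So $I$ is a section and $\sigma$ is its adjoint transformation. The $\calb$-component of $\sigma$ is an equivalence, so $\cofib(\sigma)$ takes values in $\calf\subset\calb_1$.
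\end{proof}

\begin{lem}\label{lem:kill}
Let $R:\calb\to\cala$ be a functor with a section $I$. Suppose that the defect of $I$ is $XJ$, with $J:\cala\to\calf$ and $X:\calf\to\calb$. Then $R$ extends to a functor $R':\calb'=\langle\calb,\calf\rangle\to\cala$ with $D_{R'}=0$.
\end{lem}

\begin{proof}
Write $\epsilon:RR^!\to\id_{\cala}$ for the counit and $I\to R^!\xrightarrow{\mu}XJ$ for the given fiber sequence. Let $L$ be the left adjoint of $J$, with unit $\eta:\id_{\calf}\to JL$ and counit $e:LJ\to\id_{\cala}$. Define $\beta:\calf\to\calb$ by the pullback square
\[
\xymatrix{
\beta\ar[r]^-{p}\ar[d]&R^!L\ar[d]^{\mu L}\\
X\ar[r]^-{X\eta}&XJL.
}
\]
Put
\[
\psi=(\epsilon L)\circ(Rp):R\beta\to L,\qquad \theta=(R^!e)\circ(pJ):\beta J\to R^!.
\]
Let $\calb'=(\id_{\calb}\downarrow\beta)$, with objects $(b,x,\phi:b\to\beta x)$, and let
\[
R'(b,x,\phi)=\cofib\big(Rb\xrightarrow{R\phi}R\beta x\xrightarrow{\psi}Lx\big).
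\]
Since $R'(b[-1],0,0)=Rb$, this extends $R$.

For $a\in\cala$, adjunction gives
\[
\Hom(R'(b,x,\phi),a)=\fib\big(\Hom(x,Ja)\to\Hom(b,R^!a)\big),
\]
where the map sends $h$ to $\theta_a\circ\beta(h)\circ\phi$. By \eqref{eq:hom},
\[
R'^!=\big(\fib\theta,\;J,\;\fib\theta\to\beta J\big).
\]
Therefore $R'R'^!=\cofib(R\fib\theta\to LJ)$ is the pushout of $LJ\leftarrow R\beta J\to RR^!$. The counit of $R'$ is the map from this pushout determined by the square
\begin{equation}\label{eq:counit}\tag{$\dagger$}
\vcenter{\xymatrix{
R\beta J\ar[r]^{R\theta}\ar[d]_{\psi J}&RR^!\ar[d]^{\epsilon}\\
LJ\ar[r]^{e}&\id_{\cala}.
}}
\end{equation}
It remains to show that \eqref{eq:counit} is a pushout square.

Consider the commutative diagram
\[
\xymatrixcolsep{4pc}\xymatrix{
ILJ\ar@{=}[r]\ar[d]&ILJ\ar[r]^{Ie}\ar[d]&I\ar[d]\\
\beta J\ar[r]^{pJ}\ar[d]&R^!LJ\ar[r]^{R^!e}\ar[d]^{\mu LJ}&R^!\ar[d]^{\mu}\\
XJ\ar[r]^{X\eta J}&XJLJ\ar[r]^{XJe}&XJ.
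}
\]
Its columns are fiber sequences. The composite along the bottom row is the identity, by the triangle identity for $L\dashv J$. Hence the rectangle formed by the upper two rows is a pushout. Apply $R$ to this rectangle and place it on top of \eqref{eq:counit}. The vertical composites in the resulting diagram are the maps $RILJ\to LJ$ and $RI\to\id_{\cala}$ given by the section. Both are equivalences, so the outer square is a pushout. The upper square is also a pushout, and it follows that \eqref{eq:counit} is one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
Apply Lemma \ref{lem:section} to $R$, and then Lemma \ref{lem:kill} to $R_1$.
\end{proof}

\begin{rmk}
The choice $\beta=R^!L$ in Lemma \ref{lem:kill} would give the gluing of $R$ and $L$ considered in \cite{KPS}. Its twist is $D_RD_L[1]$, as in their product formula for the monodromy. Passing to the pullback $\beta$ changes the morphisms between the two pieces by exactly the amount needed to cancel this product.
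\end{rmk}

\section{Motives and stable equivalence}\label{sec:motives}

Here we show that the hypothesis of Theorem \ref{thm:surgery} can be checked in $K$-theory, and we deduce the stable classification. Fix a class $\fZ$ of categories, at least one of which is nonzero.

\subsection{Isometries and the realization theorem}

\begin{defn}\label{def:motive}
The additive category $\Mot$ has an object $U(\cala)$ for each category $\cala$. The morphisms from $U(\cala)$ to $U(\calb)$ form the group $K_0(\Fun(\cala,\calb))$. We put $\one=U(\Perf k)$. A \emph{phantom} is a category $\calp$ with $U(\calp)=0$, that is, with $[\id_{\calp}]=0$. We allow $\calp=0$.

The category $\Mot_{\fZ}$ is the quotient of $\Mot$ by the ideal spanned by the classes of functors that factor through a member of $\fZ$.
\end{defn}

Our phantoms are the universal phantoms of \cite{GO}. If $\cala=\langle\cala_1,\dots,\cala_n\rangle$, then $\id_{\cala}$ is an iterated extension of the projection functors, so $U(\cala)=\bigoplus U(\cala_i)$. Since $\one$ has endomorphism ring $\ZZ$, a direct summand of $\one^{\oplus n}$ is again a sum of copies of $\one$.

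Passage to right adjoints is an exact anti-equivalence $\Fun(\cala,\calb)\to\Fun(\calb,\cala)$, whose inverse is passage to left adjoints. Both preserve the property of factoring through a given category. We therefore get additive bijections $f\mapsto f^!$ on the morphism groups of $\Mot$ and of $\Mot_{\fZ}$, with $(gf)^!=f^!g^!$ and $1^!=1$.

\begin{defn}
A morphism $f$ in $\Mot$ or $\Mot_{\fZ}$ is an \emph{isometry} if $f^!f=1$. Two motives are \emph{isometric} if there is an invertible isometry between them.
\end{defn}

Because $\Hom(Fa,Fa')=\Hom(a,F^!Fa')$, the class $[F]$ is an isometry in $\Mot$ exactly when the bimodules $\Hom_{\calb}(F-,F-)$ and $\Hom_{\cala}(-,-)$ have the same $K_0$-class. This is what ``preserves Euler forms'' means in Theorem \ref{thm:classification}.

\begin{defn}
A category is \emph{$\fZ$-cellular} if it has a semiorthogonal decomposition, possibly empty, whose components are equivalent to members of $\fZ$. It is \emph{$\fZ$-negligible} if it is admissible in a $\fZ$-cellular category. A \emph{$\fZ$-stabilization} of $\calb$ is a fully faithful functor $j:\calb\to\calb^+$ whose complement is $\fZ$-cellular.
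\end{defn}

A negligible category is zero in $\Mot_{\fZ}$. So the class of a stabilization $j$ is invertible in $\Mot_{\fZ}$, with inverse $[j^!]$.

\begin{thm}\label{thm:general}
For a morphism $f:U(\cala)\to U(\calb)$ in $\Mot_{\fZ}$, the following are equivalent.
\begin{enumerate}
\item $f$ is an isometry.
\item There are a $\fZ$-stabilization $j:\calb\to\calb^+$ and a fully faithful functor $i:\cala\to\calb^+$ such that $[i]=[j]f$ in $\Mot_{\fZ}$.
\end{enumerate}
In that case, $f$ is invertible if and only if the complement of $\cala$ in $\calb^+$ is $\fZ$-negligible.
\end{thm}

The proof needs one lemma.

\begin{lem}\label{lem:factor}
A functor $F:\cala\to\calb$ whose class vanishes in $\Mot_{\fZ}$ factors through a $\fZ$-cellular category.
\end{lem}

\begin{proof}
Let $\cals\subset\Fun(\cala,\calb)$ be the full subcategory of functors that factor, up to equivalence, through a $\fZ$-cellular category. It is closed under shifts. It is also closed under cofibers. Indeed, let $\phi:N_1J_1\to N_2J_2$ be a morphism of functors, where $J_s:\cala\to\calf_s$ and $N_s:\calf_s\to\calb$ with $\calf_1,\calf_2$ cellular. Then $\cofib(\phi)$ is the composite
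\[
\cala\xrightarrow{(J_1,J_2,\phi)}(N_1\downarrow N_2)\xrightarrow{\ \cofib\ }\calb,
\]
and $(N_1\downarrow N_2)=\langle\calf_1,\calf_2\rangle$ is cellular.

Choose a nonzero object $z$ in some $\calz\in\fZ$. For $a\in\cala$ and $b\in\calb$, the composite of $\Hom(a,-)\otimes z:\cala\to\calz$ and $\Hom(z,-)\otimes b:\calz\to\calb$ has $\Hom(a,-)\otimes b$ as a direct summand. Hence every functor is a direct summand of an object of $\cals$. In other words, $\cals$ is dense.

Thomason's theorem \cite[Theorem 2.1]{Th} says that an object of a triangulated category lies in a strictly full dense triangulated subcategory $\cals$ if and only if its class lies in the image of $K_0(\cals)$. By hypothesis, $[F]$ is an integer combination of classes of objects of $\cals$. So $F\in\cals$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
If (2) holds, then $1=[i]^![i]=f^![j]^![j]f=f^!f$.

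Assume (1). Every $K_0$-class is the class of an object, so $f=[F]$ for some functor $F$. Put $R=F^*$, so that $R^!=F$. Then $[RF]^!=[F]^![R]^!=f^!f=1$. Hence $[RF]=1$, and $[D_R]=0$ in $\Mot_{\fZ}$. By Lemma \ref{lem:factor}, $D_R$ factors through a cellular category $\calf$.

Theorem \ref{thm:surgery} now gives a stabilization $j:\calb\to\calb^+=\langle\calf,\calb,\calf\rangle$ and a functor $R^+$ with $R^+j\simeq R$, whose right adjoint $i$ is fully faithful. Taking right adjoints in $R^+j\simeq R$ gives $j^!i\simeq F$. Thus $[i]=[j]f$, which proves (2).

Finally, let $\caln$ be the complement of $\cala$ in $\calb^+$. The morphism $f$ is invertible if and only if $[i]$ is, that is, if and only if $U(\caln)=0$ in $\Mot_{\fZ}$. This holds when $\caln$ is negligible. Conversely, if it holds, then the morphism $U(\caln)\to U(0)$ is an isometry. By the implication just proved, $\caln$ embeds in a stabilization of the zero category, which is cellular.
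\end{proof}

\begin{cor}\label{cor:stable}
The motives of $\cala$ and $\calb$ are isometric in $\Mot_{\fZ}$ if and only if there is a category with decompositions $\langle\cala,\caln'\rangle=\langle\calb,\caln\rangle$ in which $\caln$ and $\caln'$ are $\fZ$-negligible. One can then take $\caln$ to be $\fZ$-cellular.
\end{cor}

\begin{proof}
An invertible isometry produces such a category by Theorem \ref{thm:general}. Conversely, given such a category, the embeddings $i$ of $\cala$ and $j$ of $\calb$ are invertible isometries in $\Mot_{\fZ}$. Hence so is $[j]^{-1}[i]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
Take for $\fZ$ the class of all phantoms over $\CC$. It has a nonzero member by \cite{GO}. For this class $\Mot_{\fZ}=\Mot$, and the cellular and the negligible categories are exactly the phantoms. Now apply Theorem \ref{thm:general} and Corollary \ref{cor:stable}.
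\end{proof}

\subsection{Two special cases}

In both examples $k=\CC$.

\begin{example}[Seifert forms]\label{ex:seifert}
Let $v_1,\dots,v_n\in K_0(\calb)$ be numerically exceptional: $\chi(v_s,v_s)=1$, and $\chi(v_t,v_s)=0$ for $t>s$. Let $\cala$ be \emph{any} category with a full exceptional collection $E_1,\dots,E_n$ that has the same Gram matrix. Then $U(\cala)=\one^{\oplus n}$, and $[E_s]\mapsto v_s$ defines a morphism $f:U(\cala)\to U(\calb)$. The integer matrix $f^!f$ satisfies $\chi(x,f^!fy)=\chi(x,y)$ for $x,y\in K_0(\cala)$, so $f^!f=1$.

Hence $\cala$ embeds in a gluing of $\calb$ with a phantom, in such a way that $E_s$ has class $v_s$. So every numerically exceptional collection lifts to an exceptional collection after a phantom is added, and its dg algebra can be prescribed. Likewise, two categories of thimbles with congruent Seifert forms differ only by phantoms.
\end{example}

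\begin{example}[Birational invariants]
Let $n\geq2$, and let $\fZ$ consist of the derived categories of smooth projective varieties of dimension at most $n-2$. The blow-up of a smooth projective $n$-fold along a smooth center is a $\fZ$-stabilization. By weak factorization \cite{AKMW}, the class of $\Perf(X)$ under the equivalence relation of Corollary \ref{cor:stable} is therefore a birational invariant of smooth projective $n$-folds $X$. It is a coarse but well-defined version of Kuznetsov's Griffiths component \cite{Ku}. The corollary identifies this invariant with the isometry class of the motive of $X$ in $\Mot_{\fZ}$.
\end{example}

\section{Orbifolds of phantoms}\label{sec:phantom}

The goal of this section is Theorem \ref{thm:seed}, together with a variant for the group $(\ZZ/6)^2$. In \S\ref{subsec:surfaces} we construct a phantom with many symmetries. In \S\ref{subsec:numerical} we show that the Euler form of its orbifold takes the value $1$, and we use Theorem \ref{thm:classification} to produce an exceptional object.

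\subsection{Two surfaces with symmetries}\label{subsec:surfaces}

We write $e(S)$ for the topological Euler characteristic.

\begin{prop}\label{prop:surfaces}
For each $p\in\{2,3\}$ there is a smooth projective surface $S_p$ with $p_g=q=0$ and a faithful action of $G_p=(\ZZ/p)^2$, with the following properties.
\begin{enumerate}
\item $CH_0(S_p)=\ZZ$, and the torsion subgroup of $\Pic(S_p)$ is a $p$-group.
\item $S_p$ has an exceptional collection of $e(S_p)$ line bundles, each isomorphic to all of its $G_p$-translates.
\item Some element $\tau_p\in G_p$ of order $p$ fixes a curve of positive genus pointwise.
\item $\Perf([S_p/G_p])$ has a full exceptional collection of length greater than $p^2e(S_p)$.
\end{enumerate}
\end{prop}

We will use the standard decomposition of a root stack \cite[\S4]{BLS}. Let $Z_1,\dots,Z_s$ be smooth divisors with normal crossings on a smooth projective variety $W$. The category of perfect complexes on the stack obtained by extracting $p$-th roots of all the $Z_t$ has a semiorthogonal decomposition with $(p-1)^{|T|}$ copies of $\Perf(\bigcap_{t\in T}Z_t)$ for each subset $T\subset\{1,\dots,s\}$. The empty subset contributes $\Perf(W)$.

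\begin{proof}
\emph{The case $p=2$.} Let $S_2$ be a Burniat surface with $K^2=6$. The following facts are in Alexeev--Orlov \cite[\S\S2, 4]{AO}. The surface has $p_g=q=0$ and $e(S_2)=6$, and the torsion subgroup of its Picard group is $(\ZZ/2)^6$. It is a $G_2$-cover of the del Pezzo surface of degree $6$. The branch divisor consists of twelve smooth rational curves with normal crossings, and two branch curves that meet have different inertia groups. The reduced preimages of the twelve curves have genus $1$ or $2$, and they generate $\Pic(S_2)$. Finally, $S_2$ has an exceptional collection of six line bundles.

Bloch's conjecture holds for $S_2$ by \cite{IM}, which gives (1). The twelve generators of $\Pic(S_2)$ are $G_2$-stable, which gives (2). Each of them is fixed pointwise by an involution, which gives (3). The stack $[S_2/G_2]$ is obtained from the del Pezzo surface by extracting square roots of the twelve branch curves. It therefore has a full exceptional collection of length at least $6+12\cdot2>24$, which gives (4).

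\emph{The case $p=3$.} We use a surface of Bauer and Catanese \cite{BC}, on which exceptional collections of length four were found by Lee \cite{Le}. We give explicit formulas so that the symmetry is visible. Let $C\subset\PP^1\times\PP^1$ be the smooth curve of bidegree $(3,3)$ and genus $4$ with affine equation
\[
1+x^3+y^3-x^3y^3=0.
\]
The group $H=(\ZZ/3)^2$ acts by multiplying $x$ and $y$ by cube roots of unity. The quotient is $\PP^1$, and there are four branch points. The nontrivial stabilizers are the two coordinate subgroups of $H$.

The automorphism $\alpha(a,b)=(a+b,a-b)$ of $H$ takes neither coordinate subgroup to a coordinate subgroup. So its graph $H_\alpha\subset H\times H$ acts freely on $C\times C$. Put
\[
S_3=(C\times C)/H_\alpha,\qquad G_3=(H\times H)/H_\alpha.
\]
Since $C/H$ is rational, $q=0$. Since $\chi(\calo_{S_3})=(-3)^2/9=1$, also $p_g=0$. Moreover $e(S_3)=(-6)^2/9=4$.

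The group $H^2(S_3,\ZZ[1/3])$ embeds in $H^2(C\times C,\ZZ[1/3])$, so it is torsion-free. Bloch's conjecture holds for surfaces with $p_g=0$ that are dominated by a product of curves \cite{Ki}. This proves (1).

The line bundle $A=\calo_C(2,-1)$ is $H$-linearized. It has no cohomology, because $\calo(2,-1)$ and $\calo(-1,-4)$ have none on $\PP^1\times\PP^1$. The $(H\times H)$-linearized bundles
\[
A\boxtimes A,\qquad A\boxtimes\calo,\qquad\calo\boxtimes A,\qquad\calo\boxtimes\calo
\]
descend to $G_3$-equivariant line bundles on $S_3$. These are exceptional because $p_g=q=0$. On $C\times C$, the mapping complex from any of the four to an earlier one has $R\Gamma(C,A)=0$ as a tensor factor. This proves (2).

Let $h\neq0$ fix a point $c\in C$, and let $\tau_3$ be the class of $(h,0)$. It fixes the image of $\{c\}\times C$ pointwise. This image is the \'etale quotient $C/\langle\alpha(h)\rangle$, which has genus $2$. This proves (3).

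Finally, $[S_3/G_3]=[C/H]\times[C/H]$. The stack $[C/H]$ is $\PP^1$ with cube roots extracted at four points, so it has a full exceptional collection of length $10$. Since $100>36$, this proves (4).
\end{proof}

\begin{construction}
Write $\Perf(S_p)=\langle\call_p,\calp_p\rangle$, where $\call_p$ is generated by the collection in Proposition \ref{prop:surfaces}(2). Both components are $G_p$-stable. Put
\[
\calp_0=\calp_2\otimes\calp_3.
\]
This category carries an action of $G_2\times G_3=(\ZZ/6)^2$, and hence of its subgroup $\langle\tau_2\rangle\times\langle\tau_3\rangle=\ZZ/6$.
\end{construction}

\begin{thm}[Gorchinskiy--Orlov {\cite[Theorems 1.12, 1.14 and \S4]{GO}}]
Let $S$ and $S'$ be smooth projective complex surfaces with $p_g=q=0$ and $CH_0=\ZZ$, whose Picard groups have torsion subgroups of coprime orders. Suppose that they have exceptional collections of lengths $e(S)$ and $e(S')$. Then the tensor product of the orthogonals to these collections has zero motive.
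\end{thm}

In particular $\calp_0$ is a phantom.

\subsection{An exceptional object in the orbifold}\label{subsec:numerical}

Let $\Knum(\cala)$ be the quotient of $K_0(\cala)$ by the kernel of the Euler form. The left and right kernels agree by Serre duality. Call $\cala$ \emph{unimodular of rank $r$} if $\Knum(\cala)\simeq\ZZ^r$ and the Euler form on it is unimodular.

For $\cala=\langle\cala_1,\cala_2\rangle$, adjunction shows that a numerically trivial class in $\cala_s$ stays numerically trivial in $\cala$. Hence $\Knum(\cala)=\Knum(\cala_1)\oplus\Knum(\cala_2)$, with a block triangular Euler form. So $\cala$ is unimodular if and only if both components are, and the ranks add.

A connected smooth projective curve is unimodular of rank $2$. A surface $W$ with $p_g=q=0$ is unimodular of rank $e(W)$. This follows from Riemann--Roch and Poincar\'e duality, since $\Pic(W)=H^2(W,\ZZ)$.

Suppose that a finite group $\Gamma$ acts on a category and fixes the isomorphism class of an exceptional object $E$. Then $\langle E\rangle^\Gamma$ is the category of perfect modules over a twisted group algebra of $\Gamma$. It is therefore unimodular of rank at most $|\Gamma|$.

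\begin{lem}\label{lem:unimodular}
Let $p\in\{2,3\}$, and let $\Gamma$ be either $\langle\tau_p\rangle$ or $G_p$. Then $\calp_p^\Gamma$ is unimodular of positive rank. If $\Gamma=G_p$, its motive is a sum of copies of $\one$.
\end{lem}

\begin{proof}
Suppose first that $\Gamma=G_p$. Then $\Perf([S_p/\Gamma])=\langle\call_p^\Gamma,\calp_p^\Gamma\rangle$, and $\call_p^\Gamma$ has rank at most $p^2e(S_p)$. Both claims follow from Proposition \ref{prop:surfaces}(4).

Now let $\Gamma=\langle\tau_p\rangle$. We first remove the isolated fixed points. If $\tau_p$ acts by a scalar on the tangent space at such a point, blowing it up replaces it by a fixed curve. The only other possibility is that $p=3$ and the eigenvalues are $\zeta,\zeta^2$. In that case the blow-up has two new isolated fixed points, both of the scalar type. We thus obtain an equivariant iterated blow-up $S\to S_p$ whose fixed locus is a smooth curve $Z$, possibly disconnected. By Proposition \ref{prop:surfaces}(3), $b_1(Z)>0$.

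The blow-up formula gives a $\Gamma$-stable decomposition $\Perf(S)=\langle\call,\calp_p\rangle$, where $\call$ is generated by an exceptional collection of $n=e(S)$ invariant objects. Their Chern characters are linearly independent, so they form a basis of $H^*(S,\QQ)$. Hence $\Gamma$ acts trivially on $H^*(S,\QQ)$. The quotient $W=S/\Gamma$ is therefore a smooth surface with $p_g=q=0$ and $e(W)=n$. By the Lefschetz fixed point formula, $e(Z)=n$ as well, so $2b_0(Z)=n+b_1(Z)$.

The stack $[S/\Gamma]$ is the $p$-th root stack of $W$ along $Z$. So $\Perf([S/\Gamma])$ is unimodular of rank
\[
e(W)+(p-1)\cdot2b_0(Z)=pn+(p-1)b_1(Z).
\]
Its component $\call^\Gamma$ has rank at most $pn$. The complement $\calp_p^\Gamma$ is therefore unimodular of positive rank.
\end{proof}

\begin{prop}\label{prop:seed}
Let $G$ be $\ZZ/6$ or $(\ZZ/6)^2$. There is a phantom $\calp$ with a $G$-action such that $\calp^G$ contains an exceptional object. For $G=(\ZZ/6)^2$ one can arrange that $U(\calp^G)$ is a sum of copies of $\one$.
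\end{prop}

\begin{proof}
Write $G=\Gamma_2\times\Gamma_3$, with $\Gamma_p$ as in Lemma \ref{lem:unimodular}. That lemma gives a pair of classes with Euler pairing $1$ in each $\calp_p^{\Gamma_p}$. Their exterior products are classes $v,w$ in $K_0$ of $\calp_0^G=\calp_2^{\Gamma_2}\otimes\calp_3^{\Gamma_3}$ with $\chi(v,w)=1$.

Choose a finite-dimensional graded vector space $V$ with trivial $G$-action and with Euler characteristic $1-\chi(v,v)-\chi(w,w)$. Put
\[
\calp_1=(\id_{\calp_0}\downarrow V\otimes-)=\langle\calp_0,\calp_0\rangle.
\]
This is a phantom with a $G$-action, and $\calp_1^G=\langle\calp_0^G,\calp_0^G\rangle$ is given by the same formula. Let $u\in K_0(\calp_1^G)$ be the sum of $v$ in the first component and $w$ in the second. Then
\[
\chi(u,u)=\chi(v,v)+\chi(w,w)+\chi(V)\,\chi(v,w)=1.
\]
So $u:\one\to U(\calp_1^G)$ is an isometry. By Theorem \ref{thm:classification}, some gluing of $\calp_1^G$ with a phantom $\calf$ contains an exceptional object. By Construction \ref{con:glue}, this gluing has the form $(\gamma\downarrow\id)$ for a functor $\gamma:\calf\to\calp_1^G$.

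By the universal property of $\calp_1^G$, the functor $\gamma$ is the same as an equivariant functor $\bar\gamma:\calf\to\calp_1$, where $G$ acts trivially on $\calf$. Put
\[
\calp=(\bar\gamma\downarrow\id_{\calp_1})=\langle\calf,\calp_1\rangle.
\]
This is a phantom with a $G$-action, and $\calp^G=(\bar\gamma^G\downarrow\id)$. The functor $\calf\to\calf^G$ that equips an object with the trivial linearization is fully faithful, since $|G|$ is invertible. Its composite with $\bar\gamma^G$ is $\gamma$. By \eqref{eq:hom}, $(\gamma\downarrow\id)$ is therefore a full subcategory of $\calp^G$, so $\calp^G$ contains an exceptional object.

Finally, $\calp^G=\langle\calf^G,\calp_0^G,\calp_0^G\rangle$, and $\calf^G=\calf\otimes\Perf(BG)$ is a phantom. So the last assertion follows from Lemma \ref{lem:unimodular}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seed}]
It remains to show that the order $6$ is minimal. A group of smaller order is an $\ell$-group for some prime $\ell$. Let $L_{K(1)}K$ denote $K(1)$-localized algebraic $K$-theory at $\ell$. Clausen, Mathew, Naumann and Noel \cite{CMNN} prove that
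\[
L_{K(1)}K(\cala^G)\simeq\big(L_{K(1)}K(\cala)\big)^{hG}
\]
whenever a finite $\ell$-group $G$ acts on an idempotent complete stable $\infty$-category $\cala$ in which $\ell$ is invertible. If $\cala$ is a phantom, then $K(\cala)=0$ by additivity, so the left side vanishes. An exceptional object of $\cala^G$ would split off a copy of $L_{K(1)}K(\CC)$ from it. This spectrum is nonzero: by Suslin's theorem it is $\ell$-adic complex $K$-theory.
\end{proof}

\section{Orbifold presentations}\label{sec:orbifold}

We now prove Theorem \ref{thm:orbifold}. The remaining step is to embed a phantom in a category with a full exceptional collection without losing the group action. We do this by gluing on all translates of one complement, and pairing each translate with its own copy of the phantom.

\begin{prop}\label{prop:equivariant}
Let a group $G$ of order $n$ act on a category $\calq$. Suppose that some gluing $\cale_0=\langle\calq,\caln\rangle$ has a full exceptional collection, where no action on $\cale_0$ is assumed. Then there is a category $\cale$ with a full exceptional collection and a $G$-action such that
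\[
\cale^G=\langle\underbrace{\calq^G,\dots,\calq^G}_{n},\caln\rangle.
\]
\end{prop}

\begin{proof}
Write $\cale_0=(\id_{\calq}\downarrow\beta)$ with $\beta:\caln\to\calq$, and list the elements of $G$ as $g_1,\dots,g_n$.

Let $\widetilde{\caln}=\caln_1\times\dots\times\caln_n$ be the $G$-category induced from $\caln$. Thus $G$ permutes the $n$ copies of $\caln$ simply transitively, and $\widetilde{\caln}^G\simeq\caln$. By the universal property of induction, $\beta$ extends to an equivariant functor
\[
\tilde\beta:\widetilde{\caln}\to\calq,\qquad(x_t)\mapsto\bigoplus_tg_t\beta(x_t).
\]
Let $\widetilde{\calq}=\calq_1\times\dots\times\calq_n$ be a product of copies of $\calq$, with $G$ acting on each factor separately and \emph{not} permuting the factors. The direct sum functor $\Sigma:\widetilde{\calq}\to\calq$ is equivariant. Put
\[
\cale=(\Sigma\downarrow\tilde\beta)=\langle\widetilde{\calq},\widetilde{\caln}\rangle.
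\]
Then $G$ acts on $\cale$, and $\cale^G$ has the stated decomposition.

Now forget the action. In $\cale$, the $\calq_s$ are mutually orthogonal and so are the $\caln_t$. For $y\in\calq_s$ and $x\in\caln_t$ we have $\Hom(y,x)=\Hom_{\calq}(y,g_t\beta x)$. Since $g_t$ is an autoequivalence,
\[
\langle\calq_t,\caln_t\rangle=(\id_{\calq}\downarrow g_t\beta)\simeq\cale_0.
\]

Let $\calt_t\subset\cale$ be generated by $\calq_1,\dots,\calq_t,\caln_1,\dots,\caln_t$. It is a gluing of smooth and proper categories, so it is smooth and proper, hence admissible. It has the decomposition
\[
\calt_t=\big\langle\,\calq_1\times\dots\times\calq_{t-1},\ \langle\calq_t,\caln_t\rangle,\ \caln_1\times\dots\times\caln_{t-1}\,\big\rangle,
\]
and the two outer components generate $\calt_{t-1}$. Taking the quotient by the first component and then by the last leaves the middle one. So $\calt_t/\calt_{t-1}\simeq\cale_0$.

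The chain $0=\calt_0\subset\calt_1\subset\dots\subset\calt_n=\cale$ of admissible subcategories thus gives a semiorthogonal decomposition of $\cale$ into $n$ copies of $\cale_0$. Hence $\cale$ has a full exceptional collection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbifold}]
Let $G$ be $\ZZ/6$ or $(\ZZ/6)^2$. Let $\calp$ be the phantom of Proposition \ref{prop:seed}, and let $E\in\calp^G$ be an exceptional object. Put $\calq=\calc\otimes\calp$, with $G$ acting on the second factor. The functor $c\mapsto c\otimes E$ embeds $\calc$ fully faithfully in $\calq^G=\calc\otimes\calp^G$.

The class of $\id_{\calq}=\id_{\calc}\otimes\id_{\calp}$ vanishes, so $\calq$ is a phantom. By Theorem \ref{thm:general} with $\fZ=\{\Perf\CC\}$ and $\calb=0$, or by \cite{Ef}, some gluing $\cale_0=\langle\calq,\caln\rangle$ has a full exceptional collection. Proposition \ref{prop:equivariant} gives a $G$-category $\cale$ with a full exceptional collection such that $\calc\subset\calq^G\subset\cale^G$. This proves (1) and the first assertion of (2).

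The motive $U(\caln)=U(\cale_0)$ is $\one^{\oplus r}$ for some $r$. For $G=(\ZZ/6)^2$ we have $U(\calp^G)\simeq\one^{\oplus s}$, where $s\geq1$ does not depend on $\calc$. Hence $U(\cale^G)\simeq U(\calc)^{\oplus36s}\oplus\one^{\oplus r}$.
\end{proof}

\begin{cor}
For every category $\calc$ there is a category $\cald\supset\calc$, with $U(\cald)\simeq U(\calc)^{\oplus m}\oplus\one^{\oplus r}$ and with an action of $(\ZZ/6)^2$, whose orbifold has a full exceptional collection.
\end{cor}

\begin{proof}
Take $\cald=\cale^G$ as in Theorem \ref{thm:orbifold}(2). Since $G$ is abelian, its character group $\widehat G$ acts on $\cale^G$, and $(\cale^G)^{\widehat G}\simeq\cale$ by Elagin's reversion theorem \cite{El2}.
\end{proof}

\begin{cor}\label{cor:reduction}
\hfill
\begin{enumerate}
\item Every smooth and proper category over $\CC$ is geometric if and only if the class of geometric categories is closed under orbifolds by $\ZZ/2$ and by $\ZZ/3$.
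\item Blanc's lattice conjecture \cite{Bl} holds for all smooth and proper categories if and only if it holds for all $\ZZ/6$-orbifolds of categories with a full exceptional collection.
\end{enumerate}
\end{cor}

\begin{proof}
The forward implications hold because orbifolds are smooth and proper. For the converse in (1), the category $\cale$ of Theorem \ref{thm:orbifold}(1) is geometric by \cite[\S5]{Or}. We have $\cale^{\ZZ/6}=(\cale^{\ZZ/2})^{\ZZ/3}$, and admissible subcategories of geometric categories are geometric. The conjecture in (2) asserts that the Chern character $K^{\mathrm{top}}\otimes\CC\to HP$ is an equivalence. This is a natural transformation of additive invariants, so the property passes to semiorthogonal components.
\end{proof}

\begin{rmk}
Theorem \ref{thm:orbifold} also captures functors. Given $F:\calb\to\cala$, for instance a functor with a relative Calabi--Yau structure in the sense of \cite{KPS}, apply the theorem to $(F\downarrow\id_{\cala})$. Then $\calb$ and $\cala$ are components of a single orbifold $\cale^G$, and $F$ is the gluing functor between them.
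\end{rmk}

\section{Further directions}\label{sec:further}

Corollary \ref{cor:stable} makes one of the two complements cellular, but the other is only negligible. For stabilization by thimbles, the first case of the remaining question is a categorical $h$-cobordism problem.

\begin{question}
Is every phantom the complement of an exceptional collection in a category that has a full exceptional collection, as in Krah's example \cite{Kr}?
\end{question}

Theorem \ref{thm:seed} shows that our proof of Theorem \ref{thm:orbifold} cannot work with a smaller group. It does not show that the conclusion fails for smaller groups.

\begin{problem}
For a prime $p$, determine which categories are components of $\ZZ/p$-orbifolds of categories with a full exceptional collection. Does the derived category of every smooth projective variety occur?
\end{problem}

Finally, the gluing theorem of \cite{KPS} preserves relative Calabi--Yau structures, while the surgery of Lemma \ref{lem:kill} makes no attempt to do so.

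\begin{problem}
Find an analogue of Theorem \ref{thm:general} for functors with a relative Calabi--Yau structure and a fixed Calabi--Yau target, where stabilization means adding singular points to a perverse Schober.
\end{problem}

\end{document}
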